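\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs}
\usepackage[margin=28truemm]{geometry}
\usepackage{hyperref}

\title[Quasi-projective moduli of Calabi--Yau fibrations]{On quasi-projective moduli spaces of Calabi--Yau fibrations over K-polystable bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
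\newcommand{\cH}{\mathcal{H}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
We construct a good moduli space of polarized klt varieties with semiample anticanonical divisor whose anticanonical fibration has a K-polystable base. The dimension of the base and the Calabi--Yau fibers are arbitrary. We prove that this space is a quasi-projective scheme on which the adiabatic limit of the CM line bundle is ample. In particular, the Hashizume--Hattori moduli space of K-stable Calabi--Yau fibrations over curves of negative Kodaira dimension is quasi-projective.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moduli problem}
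Odaka's K-moduli conjecture (see \cite[Conjecture 1.1]{HH}) predicts that K-polystable polarized varieties with fixed numerical data are parametrized by a quasi-projective scheme. The CM line bundle is expected to be ample on it. For log Fano pairs this is a theorem (\cite{ABHLX}, \cite{XZ}, \cite{LXZ}). Varieties with semiample anticanonical divisor form a natural next class. They are Calabi--Yau fibrations over bases of Fano type, and their moduli spaces are in general not proper.

Hashizume and Hattori \cite[Theorems 1.3 and 1.4]{HH} treated the case where the base is a curve and the fibration is uniformly adiabatically K-stable. They obtained a separated Deligne--Mumford stack of finite type, whose coarse moduli space is an algebraic space. In \cite{HH2} they proved that the \emph{seminormalization} of this space is quasi-projective when the general fibers are abelian varieties, or symplectic varieties smoothable to irreducible holomorphic symplectic manifolds. For semiample $K_X$, quasi-projectivity after seminormalization or normalization is studied in \cite{Hat26} and \cite{Ji26}. Such results do not formally extend to the moduli space itself, because ampleness on a non-proper scheme cannot be tested on the normalization \cite{Ko11}.

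In this paper we allow bases of any dimension, arbitrary fibers and polystable objects, and we prove the quasi-projectivity of the moduli space itself.

\subsection{Main results}
We work over $\C$. Let $X$ be a projective klt variety such that $-K_X$ is semiample. Let $f\colon X\to Z$ be the ample model of $-K_X$, and write $-K_X\sim_\Q f^*L$. We assume $\dim Z>0$ and call $f$ an \emph{anticanonical fibration}. As in \cite{HH}, stability is expressed in terms of the base. For a prime divisor $P$ over $Z$, put
\[
\beta_X(P):=\min_E\frac{a_X(E)}{e(E/P)}-S_L(P),\qquad S_L(P):=\frac{1}{\vol(L)}\int_0^\infty\vol(L-tP)\,dt.
\]
Here $a_X$ is the log discrepancy, and $E$ runs over the prime divisors over $X$ such that $\ord_E|_{\C(Z)}=e(E/P)\ord_P$ with $e(E/P)>0$. The minimum is the log discrepancy of $P$ for the log-twisted pair $(Z,B_Z,\mathbf M)$ of the canonical bundle formula.

\begin{defn}\label{defn-stab}
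We call $X$ \emph{semistable} (resp.~\emph{stable}) if $\beta_X(P)\ge0$ (resp.~$>0$) for all $P$. We call $X$ \emph{polystable} if it is semistable and, whenever $\beta_X(P)=0$, a positive multiple of $\ord_P$ is the valuation $\wt_\rho$ of $\C(Z)$ induced by a one-parameter subgroup $\rho$ of $\Aut(X)$.
\end{defn}

If $Z$ is a curve, then $\beta_X(P)=1-\ord_P(B_Z)-\frac12\deg L$. So stability is exactly the uniform adiabatic K-stability of \cite{HH}.

Fix integers $d\ge n\ge1$, a number $u\in\Q_{>0}$ and a polynomial $h\in\Q[t]$. We set
\[
\mathfrak Z:=\left\{(X,A)\;\middle|
\begin{array}{rl}
(i)&\text{$f\colon X\to Z$ is a semistable anticanonical fibration,}\\
(ii)&\text{$\dim X=d$, $\dim Z=n$ and $L^n=u$,}\\
(iii)&\text{$A$ is an $f$-ample $\Q$-Cartier Weil divisor class,}\\
(iv)&(tA-K_X)^d=h(t)
\end{array}\right\}.
\]
Let $\sM^{\rm ss}$ be the stack of families of members of $\mathfrak Z$ (Definition \ref{defn-stack}), and let $\sM^{\rm s}$ be its stable locus. Let $\sM$ be the locus of objects that degenerate to a polystable one, that is, of points whose closure in $\sM^{\rm ss}$ contains a polystable point. For a family $\cX\to\cZ\to S$ with $-K_{\cX/S}=f^*\cL$, the Deligne pairing defines a $\Q$-line bundle
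\[
\lambda:=-\langle\cL^{n+1}\rangle_{\cZ/S}.
\]
We will see that it is the adiabatic limit of the CM line bundle, up to a positive factor.

\begin{thm}\label{main}
With the above notation, the following hold.
\begin{enumerate}
\item $\sM^{\rm ss}$ is an Artin stack of finite type with affine diagonal, and $\sM^{\rm s}\subset\sM$ are open substacks of it.
\item $\sM$ has a separated good moduli space $M$, whose closed points are the isomorphism classes of polystable members of $\mathfrak Z$. The rigidification of $\sM^{\rm s}$ by scalars is a separated Deligne--Mumford stack, whose coarse moduli space $M^{\rm s}$ is open in $M$.
\item $M$ is a quasi-projective scheme, and $\lambda$ descends to an ample $\Q$-line bundle on $M$.
\item For all sufficiently small $\epsilon\in\Q_{>0}$, the CM line bundle of the polarization $\epsilon A-K_X$ is ample on $M^{\rm s}$.
\end{enumerate}
\end{thm}

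The case $n=1$ gives the following strengthening of the main theorem of \cite{HH}.

\begin{cor}\label{cor-main}
The coarse moduli spaces in \cite[Theorem 1.3]{HH}, and those in \cite[Theorem 1.4]{HH} for negative Kodaira dimension, are quasi-projective schemes. On the latter, the CM line bundle of $\epsilon A-K_X$ is ample for all sufficiently small $\epsilon\in\Q_{>0}$.
\end{cor}

One cannot replace $\sM$ by $\sM^{\rm ss}$ in Theorem \ref{main} (2). Example \ref{ex} shows that $\sM^{\rm ss}$ has no good moduli space already for rational elliptic surfaces. We also stress that Definition \ref{defn-stab} is a condition on the base. For $n=1$, Hattori \cite{Hat} proved that stability is equivalent to a uniform K-stability of $(X,\epsilon A-K_X)$ for small $\epsilon$. We neither use nor claim such an equivalence for $n\ge2$.

\subsection{Structure of this paper and overview of proof}
In \S\ref{sec-pre} we state the known results that we use. The main ones are the K-moduli theory of log Fano pairs and the b-semiampleness theorem of Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}.

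In \S\ref{sec-forms} we encode the discriminant and moduli parts in one linear system of boundaries on $Z$. Over a curve, this is the quasimap of \cite{HH2}. A Galois symmetry shows that an average of general members is a K-semistable boundary whenever $X$ is semistable. If $X$ is polystable, the boundary can moreover be chosen to contain the locus where the fibers have no klt limit.

In \S\ref{sec-bdd} we prove boundedness. In \S\ref{sec-tools} we prove openness, and we lift degenerations of the base to klt degenerations of $X$ by the minimal model program. These results give Theorem \ref{main} (1) and (2) in \S\ref{sec-con}.

In \S\ref{sec-qp} we pull back sections of the CM line bundle from the K-moduli space of log Fano pairs, using all the boundaries at once. They define a quasi-finite map from a finite cover of $M$ to a projective space. Their growth at infinity depends only on the underlying family of varieties, and this allows us to descend ampleness to $M$.

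\section{Preliminaries}\label{sec-pre}

\subsection*{Notation and Convention}
\begin{enumerate}[(1)]
\item We follow \cite{KM} and \cite{Ko} for singularities and locally stable families. The log discrepancy for a subpair $(Y,\Delta)$ is denoted by $a_{(Y,\Delta)}$. Points are closed unless otherwise stated, and $\Q$-line bundles are written additively.
\item A \emph{Calabi--Yau variety} over a field is a geometrically connected projective klt variety $F$ with $K_F\sim_\Q0$.
\item A \emph{family} $\cX\xrightarrow{f}\cZ\to S$ over a normal variety $S$ consists of a morphism $f$ of flat projective $S$-schemes and a relatively ample $\Q$-line bundle $\cL$ on $\cZ$, such that $-K_{\cX/S}=f^*\cL$ and every $f_s$ is an anticanonical fibration.
\item A \emph{family of log Fano pairs} is a projective log $\Q$-Gorenstein family whose fibers are klt log Fano pairs.
\end{enumerate}

\subsection{Birational geometry}
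Let $\K$ be the function field of a variety and $F$ a Calabi--Yau variety over $\K$. A \emph{form of weight $k>0$} is an element $w\in H^0(F,kK_F)$. Weights are always taken sufficiently divisible. Let $\eta\neq0$ be a rational differential of top degree on $\K$. For $w\ne0$ and a prime divisor $P$ on a model of $\K$, put
\begin{equation}\label{eq-mu}
\mu_P(w):=\min_E\frac{1+\frac1k\ord_E(w\otimes\eta^k)}{e(E/P)}-(1+\ord_P\eta),
\end{equation}
where $E$ runs over the divisorial valuations of $\K(F)$ lying over $P$. This is independent of $\eta$. The number $k\mu_P(w)$ is additive in products of forms, and $\mu_P(\phi w)=\mu_P(w)+\frac1k\ord_P\phi$ for $\phi\in\K^*$. If $Q$ lies over $P$ in a finite extension of $\K$, the Hurwitz formula gives
\begin{equation}\label{eq-bc}
\mu_Q(w)=e(Q/P)\,\mu_P(w).
\end{equation}

Let $(Z,\Gamma)$ be a subpair with function field $\K$. Let $g\colon Y\to Z$ be a projective morphism from a normal variety with function field $\K(F)$. Take $K_Z=\dv\eta$ and $K_Y=\frac1k\dv(w\otimes\eta^k)$. The equation $K_Y+\Delta_Y=g^*(K_Z+\Gamma)$ defines the subboundary $\Delta_Y$ \emph{induced by $\Gamma$ and $w$}. By the definitions,
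\begin{equation}\label{eq-cbf}
\min_E\frac{a_{(Y,\Delta_Y)}(E)}{e(E/P)}=a_{(Z,\Gamma)}(P)+\mu_P(w).
\end{equation}
Thus $\mathbf M=\sum_P\mu_P(w)P$ is the moduli b-divisor of $g$. A divisor over $Y$ that lies over no $P$ dominates $Z$, and it has positive log discrepancy since $F$ is klt.

\begin{thm}\label{thm-cy}
The following hold.
\begin{enumerate}
\item {\rm(\cite{BFMT})} $\mathbf M$ is b-semiample.
\item {\rm(\cite[Theorem 3.3]{Am})} Let $(Y,\Delta)\to C$ be an lc-trivial fibration over a projective curve, whose generic fiber is a projective klt pair with effective boundary. If the moduli part has degree zero, then the generic fiber becomes constant after a finite extension of $\C(C)$.
\item {\rm(\cite{KX}, \cite{Bi22})} Let $\cF\to Y$ be a projective $\Q$-Gorenstein family of Calabi--Yau varieties over a normal variety, and let $y$ be a scheme-theoretic point of $Y$. After shrinking $Y$ around $y$, there is a proper generically finite surjection $Y'\to Y$ with the following property. The family $\cF_{Y'}$ extends to a projective locally stable family over a normal projective compactification of $Y'$, and the relative canonical divisor is pulled back from the base.
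\item {\rm(\cite{XuJ})} If $(X,\Delta)$ is a projective klt pair with $K_X+\Delta\sim_\Q0$, then $\Aut^0(X,\Delta)$ is an abelian variety of dimension $h^1(X,\cO_X)$.
\end{enumerate}
\end{thm}

Statement (3) is the properness of the moduli stack of stable Calabi--Yau pairs, applied after choosing a relatively ample effective divisor that contains no fiber near $y$.

\subsection{K-stability}
For a pair $(Z,\Gamma)$ with $L=-(K_Z+\Gamma)$ ample, put $\beta_\Gamma:=a_{(Z,\Gamma)}-S_L$. The CM line bundle of a family of log Fano pairs of dimension $n$ is $-\langle(-K_{\cZ/S}-\Gamma)^{n+1}\rangle$. Let $R$ be a DVR essentially of finite type over $\C$, with uniformizer $\varpi$. We write $S_R$ for either of
\[
\Spec R[x,y]/(xy-\varpi)\qquad\text{and}\qquad\Spec R[x],
\]
where $\Gm$ acts on $x$ and $y$ with opposite weights $\pm1$. Let $0\in S_R$ be the closed fixed point. A general reference for the next theorem is \cite{Xu}.

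\begin{thm}\label{thm-K}
Let $(Z,\Gamma)$ be a log Fano pair of dimension $n$ and volume $u$.
\begin{enumerate}[{\rm(K1)}]
\item {\rm(Fujita--Li criterion; \cite{BX}, \cite{LWX})} $(Z,\Gamma)$ is K-semistable if and only if $\beta_\Gamma\ge0$. In this case, consider the test configurations that are families of K-semistable log Fano pairs. Each has Futaki invariant zero and is determined by $\ord_{\cZ_0}|_{\C(Z)}$. The nontrivial valuations that occur are the positive integral multiples of the $\ord_P$ with $\beta_\Gamma(P)=0$. The pair is K-polystable (resp.~K-stable) if and only if all these configurations are products (resp.~trivial).
\item {\rm(\cite{Zh})} If a log Fano pair over a field of characteristic zero, with an action of an algebraic group, is not geometrically K-semistable, then $\beta<0$ for some invariant geometrically irreducible divisor over it.
\item {\rm(\cite{BLX}, \cite{LXZ})} In a family of log Fano pairs over a normal base, K-semistability and K-stability are open conditions, and K-polystability is constructible.
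\item {\rm(\cite{ABHLX})} A $\Gm$-equivariant family of K-semistable log Fano pairs over $S_R\setminus0$ extends to such a family over $S_R$.
\item {\rm(\cite{XZ}, \cite{LXZ})} K-semistable log Fano pairs with fixed dimension, volume and denominator of the boundary have a projective good moduli space. It parametrizes the K-polystable pairs, and the CM line bundle is ample on it. A family of such pairs over a punctured curve extends after a finite base change.
\item {\rm(\cite{XZ}, \cite{LXZ})} Let $(Z,\Gamma)$ be K-polystable and $\mathbb T\subset\Aut(Z,\Gamma)$ a maximal torus. There is $c>0$ such that every $\mathbb T$-invariant divisorial valuation $v$ has a twist $v_\xi$, which agrees with $v$ on $\C(Z)^{\mathbb T}$, satisfying $\beta_\Gamma(v)=\beta_\Gamma(v_\xi)\ge c\,a_{(Z,\Gamma)}(v_\xi)$.
\item {\rm(\cite{LL}, \cite{XZ2})} If $(Z,\Gamma)$ is K-semistable, its local volumes are at least $u\,n^n/(n+1)^n$. Consequently, $a_{(Z,\Gamma)}(P)\ge u/(n+1)^n$ for prime divisors $P\subset Z$, and $\Q$-Cartier Weil divisors have local Cartier index at most $(n+1)^n/u$.
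\end{enumerate}
\end{thm}

\section{Boundaries on the base}\label{sec-forms}

In this section we pass from anticanonical fibrations to log Fano pairs.

\subsection{Hodge systems}\label{subsec-hodge}
Let $F$ be a Calabi--Yau variety over $\K$, and let $Q$ lie over $P$ in a finite extension of $\K$. Suppose that $F$ has a projective locally stable model $\cF$ over the valuation ring of $Q$ with $K_\cF\sim_\Q0$. Such $Q$ and $\cF$ exist by Theorem \ref{thm-cy} (3). The special fiber $\cF_0$ is reduced and $(\cF,\cF_0)$ is lc. Hence $k\mu_Q(w)$ is the order of $w$ along $\cF_0$, and the divisors attaining the minimum in \eqref{eq-mu} for $Q$ are the lc places of $(\cF,\cF_0)$.

By adjunction and its inversion, $\cF_0$ is klt if and only if there is exactly one lc place. So this property is independent of $\cF$. It is also independent of $Q$, because it is unaffected by base change and any two choices of $Q$ are dominated by a third. We call $P$ a \emph{cusp} if $\cF_0$ is not klt.

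\begin{defn}
A form $w$ is \emph{modular} if $\mu_P(w)\ge0$ for all $P$. It is a \emph{cusp form} if in addition $\mu_P(w)>0$ for all cusps $P$. We put $\mu_P(0)=\infty$, and $\mu_P(V)=\min_{w\in V}\mu_P(w)$ for a finite-dimensional space $V$ of forms.

A \emph{Hodge system} is a finite-dimensional space $W$ of modular forms of one weight, with a subspace $W^0$ of cusp forms, such that $\mu_P(W)=0$ for all $P$ and $\mu_P(W^0)=0$ for all $P$ that are not cusps.
\end{defn}

A \emph{complete model} of $F$ is a projective locally stable family $\cF\to Y$ over a normal projective variety such that $\C(Y)/\K$ is finite, the generic fiber is $F_{\C(Y)}$, and $K_{\cF/Y}$ is the pullback of a $\Q$-line bundle $\cH$. Let $\partial\subsetneq Y$ be the closed set over which the fibers are not klt. The discussion above gives the following dictionary.
\begin{itemize}
\item Modular forms of weight $k$ are the forms that are regular sections of $k\cH$.
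\item Cusp forms are those that also vanish on $\partial$.
\item $(W,W^0)$ is a Hodge system if and only if $W$ is base point free and the base locus of $W^0$ is $\partial$.
\end{itemize}
By pulling back a complete model, we see that \eqref{eq-bc} holds for all finitely generated extensions of $\K$.

\begin{lem}\label{lem-hodge}
Hodge systems exist. Moreover, let $\cF\to Y$ be a projective $\Q$-Gorenstein family of Calabi--Yau varieties over a normal variety, such that $K_{\cF/Y}$ is the pullback of $\cH$. Then the following hold for the forms of its generic fiber.
\begin{enumerate}
\item Modular forms are regular sections of multiples of $\cH$. Pullback by any morphism $Y_1\to Y$ of normal varieties preserves modular forms, cusp forms and Hodge systems.
\item If a connected algebraic group $G$ acts on $\cF\to Y$, then every modular form is $G$-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
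By Theorem \ref{thm-cy} (1), $\mathbf M$ descends to a semiample divisor on a smooth projective model $Y_0$ of $\K$. Let $Y_0\to Y^*$ be its ample model. Take a complete model over a variety $Y'\to Y_0$ such that $\C(Y')/\K$ is Galois and the Galois group acts on $Y'$. The set $\partial\subset Y'$ is Galois invariant, since a divisor over $Y'$ has center in $\partial$ exactly when it lies over a cusp.

Let $C\not\subset\partial$ be an irreducible curve in a fiber of $Y'\to Y^*$. Then $\cH\cdot C=0$. By Theorem \ref{thm-cy} (2), the generic fiber over $C$ becomes constant after a finite extension, so it has no cusps. Hence $C\cap\partial=\emptyset$. Therefore each connected component of a fiber of $Y'\to Y^*$ is contained in $\partial$ or disjoint from it. The Galois group permutes these components transitively. So $\partial$ is the preimage of a closed set $\partial^*\subsetneq Y^*$. Let $W$ be the space of sections of a large multiple of the ample class on $Y^*$, and let $W^0$ consist of those vanishing on $\partial^*$. This is a Hodge system.

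For (1), regularity is checked at the prime divisors of $Y$. Apply Theorem \ref{thm-cy} (3) at the image of the generic point of $Y_1$. The resulting complete model pulls back to a complete model of the generic fiber over $Y_1$, and the dictionary gives the assertion.

For (2), pull back by an orbit map $G\to Y$. The family becomes constant. It has a constant complete model, so its modular forms are constant.
\end{proof}

Now let $\cX\xrightarrow f\cZ\to S$ be a family. Its \emph{forms} are the forms of the generic fiber of $f$. There is an open subset of $\cZ$, smooth over $S$ and meeting every $\cZ_s$, over which $f$ is flat with klt fibers. On it we have $\cH=-(K_{\cZ/S}+\cL)$. A form $w\neq0$ of weight $k$ is thus a rational section of $-k(K_{\cZ/S}+\cL)$. We put
\[
\Gamma_w:=\tfrac1k\dv(w),\qquad\text{so that $w$ identifies $-(K_{\cZ/S}+\Gamma_w)$ with $\cL$.}
\]
Over the smooth locus of $S$, the subboundary on $\cX$ induced by $\Gamma_w$ and $w$ is zero. The left side of \eqref{eq-cbf} is then at most $1$ for prime divisors $P\subset\cZ$. Hence $\Gamma_w\ge0$ if $w$ is modular. In this case $(\cZ,\Gamma_w)$ is a log $\Q$-Gorenstein family over the open set $\{s\mid w_s\ne0\}$, with fibers $(\cZ_s,\Gamma_{w_s})$. When $S$ is a point, \eqref{eq-cbf} reads
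\begin{equation}\label{eq-beta}
\beta_X(P)=\beta_{\Gamma_w}(P)+\mu_P(w).
\end{equation}

\subsection{General members}
Let $Z$ be a normal projective variety, and let $D$ be a Weil divisor such that $-(K_Z+\frac1kD)$ is $\Q$-Cartier and ample. Let $V\subset H^0(Z,D)$ be a nonzero subspace. For $w\in V\setminus0$ and $\bw=(w_1,\dots,w_N)\in(V\setminus0)^N$, put
\[
\Gamma_w=\tfrac1k\dv(w),\qquad\Gamma_\bw=\frac1N\sum_i\Gamma_{w_i},\qquad\beta_V(P)=\max_{w\in V\setminus0}\beta_{\Gamma_w}(P).
\]
The maximum is attained on any spanning set. We call $V$ \emph{semistable} if $\beta_V\ge0$. This is weaker than the condition of Abban--Hattori \cite{AH}, which asks that every basis of $V$ give a K-semistable pair.

\begin{lem}\label{lem-general}
Let $V$ be semistable and $N\ge\dim V+2$. For general $\bw\in V^N$, the pair $(Z,\Gamma_\bw)$ is a K-semistable log Fano pair. Moreover, $\beta_{\Gamma_\bw}(P)=0$ implies $\beta_{\Gamma_{w_i}}(P)=0$ for all $i$, and hence $\beta_V(P)=0$.
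\end{lem}

\begin{proof}
We prove the first assertion for $N\ge\dim V+1$. On a log resolution of the linear system, the crepant pullback of $\Gamma_w$ is $B+\frac1kM_w$, where $M_w$ moves in a base point free system. Since $\beta_V\geq0$, the coefficients of $B$ are less than $1$. By Bertini's theorem, $(Z,\Gamma_\bw)$ is klt for general $\bw$.

By (K3), it suffices to treat the generic point $\bw$ of $V^N$. Put $K_1=\C(V^N)$, and let $K_0$ be the fixed field of the symmetric group $\mathfrak S_N$. The boundary $\Gamma_\bw$ is defined over $K_0$. Suppose that the pair is not geometrically K-semistable. By (K2), there is a geometrically irreducible divisor $P$ over $Z_{K_0}$ with $\beta_{\Gamma_\bw}(P)<0$. The group $\mathfrak S_N$ fixes $P_{K_1}$ and permutes the $w_i$. So the numbers $\beta_{\Gamma_{w_i}}(P)$ are all equal to their average. Since the $w_i$ span $V\otimes K_1$, we get $\beta_V(P)<0$ over $\overline{K_1}$.

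The data $(Z,D,V)$ are defined over a countable algebraically closed field, and $\overline{K_1}$ is isomorphic to $\C$ over that field. We have therefore contradicted the semistability of $V$.

For the second assertion, apply the first one to the tuples obtained by omitting one $w_j$. Then $\sum_{i\ne j}\beta_{\Gamma_{w_i}}(P)\ge0$ for all $j$ and $P$. If the full sum is zero, every term is nonpositive, and hence zero.
\end{proof}

\begin{defn}
An anticanonical fibration $X\to Z$ is \emph{admissible} if there is a cusp form $\sigma\ne0$ such that $(Z,\Gamma_\sigma)$ is a K-semistable log Fano pair.
\end{defn}

Admissible fibrations are semistable by \eqref{eq-beta}. We will see that they are exactly the points of $\sM$.

\begin{prop}\label{prop-boundary}
Let $X\to Z$ be an anticanonical fibration with a Hodge system $(W,W^0)$ of weight $k$. Let $N\ge\dim W+2$, and let $\bw\in W^N$ be general.
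\begin{enumerate}
\item If $X$ is semistable, stable or polystable, then $(Z,\Gamma_\bw)$ is K-semistable, K-stable or K-polystable, respectively.
\item If $X$ is polystable, then it is admissible.
\item If $X$ is admissible, then the space of cusp forms $V_m=W^{m-1}W^0$ is semistable for all $m\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $\beta_W=\beta_X$ by \eqref{eq-beta}. One-parameter subgroups of $\Aut(X)$ preserve $\Gamma_\bw$ by Lemma \ref{lem-hodge} (2). So the assertion follows from Lemma \ref{lem-general} and (K1).

(2) Put $\Gamma=\Gamma_\bw$, and let $\mathbb T\subset\Aut(Z,\Gamma)$ be a maximal torus. It preserves each component of $\Gamma$, so each $w_i/w_1$ is an eigenfunction. The valuation of any one-parameter subgroup of $\mathbb T$ has $\beta_\Gamma=0$. By Lemma \ref{lem-general}, it vanishes on $w_i/w_1$. Hence the characters are trivial, and $w/w_1$ is $\mathbb T$-invariant for all $w\in W$.

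Pick $w_0\in W^0\setminus0$, and put $\phi=w_0^N/(w_1\cdots w_N)\in\C(Z)^{\mathbb T}$. Since $(Z,\Gamma)$ is klt, there is $c'$ with $|v(\phi)|\le c'a_{(Z,\Gamma)}(v)$ for all valuations $v$. The cusp form $\sigma=w_0^N(w_1\cdots w_N)^{m-1}$ satisfies $\Gamma_\sigma=\Gamma+\epsilon\dv\phi$, where $\epsilon=1/(mkN)$. For $m\gg0$ this boundary is klt. By (K6), every invariant divisorial valuation $v$ then satisfies
\[
\beta_{\Gamma_\sigma}(v)=\beta_\Gamma(v_\xi)-\epsilon v_\xi(\phi)\ge(c-\epsilon c')\,a_{(Z,\Gamma)}(v_\xi)\ge0.
\]
Thus $(Z,\Gamma_\sigma)$ is K-semistable by (K2).

(3) Let $\sigma$ be as in the definition of admissibility. On a complete model, $\sigma$ vanishes on the base locus of $W^0$. By the Nullstellensatz, there is $m_0$ with $\mu_P(W^0)\le m_0\,\mu_P(\sigma)$ for all $P$. For $m\ge m_0$, we get
\[
\beta_{V_m}(P)=\beta_X(P)-\tfrac1m\mu_P(W^0)\ge\beta_X(P)-\mu_P(\sigma)=\beta_{\Gamma_\sigma}(P)\ge0.\qedhere
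\]
\end{proof}

\section{Boundedness}\label{sec-bdd}

\begin{prop}\label{prop-bdd}
There are positive integers $r$ and $l$, depending only on $d,n,u,h$, such that for all $(X,A)\in\mathfrak Z$ the divisor $-rK_X$ is Cartier and base point free, $rA$ is Cartier, and $A-lK_X$ is ample.
\end{prop}

\begin{proof}
All constants below depend only on $d,n,u,h$. The volume $v$ of $A$ on a general fiber is fixed, because the coefficient of $t^{d-n}$ in $h$ is $\binom dn uv$. By \cite[Corollary 1.4]{Bi23} and \cite[Lemma 7.4]{Bi21}, there is a bounded $q$ such that $qK_X\sim-qf^*L$ for a suitable representative $L$ (cf.~the proof of \cite[Lemma 3.1]{HH}). In particular, $qf^*L$ is integral.

By Proposition \ref{prop-boundary}, there is a modular form $\sigma$ with $(Z,\Gamma_\sigma)$ K-semistable. Let $P\subset Z$ be a prime divisor, and let $E\subset X$ be a prime divisor dominating it. By \eqref{eq-cbf} and (K7),
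\[
1/e(E/P)\ge a_{(Z,\Gamma_\sigma)}(P)\ge u/(n+1)^n.
\]
Hence a bounded multiple of $L$ is integral. A further bounded multiple is Cartier by (K7), and base point free by \cite{Ko93}. Thus $-r_0K_X$ is Cartier and base point free for a fixed $r_0\ge2$.

Let $r_0B\in|-2r_0K_X|$ be general. Then $(X,B)$ is klt and $K_X+B\sim_\Q f^*L$. The coefficients of $B$, the volume $v$ and the polynomial $(K_X+B+tA)^d$ are fixed. Under these conditions, \cite[Theorem A]{Ji} gives a fixed $\tau>0$ such that $K_X+B+tA$ is nef for $0<t<\tau$. So $H=A-lK_X$ is ample for a fixed $l$, and its volume is fixed.

Apply \cite[Corollaries 1.4 and 1.6]{Bi23} to the klt Calabi--Yau pair $(X,\frac12B)$. A bounded multiple of $H$ is linearly equivalent to an effective divisor $E'$, and $(X,E')$ is log bounded. By \cite[Lemma 2.24]{Bi19}, the Cartier index of $H$ is bounded. Hence so is that of $A$.
\end{proof}

\section{Tools for construction of the moduli space}\label{sec-tools}

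\subsection{Openness}

\begin{prop}\label{prop-open}
Let $\cX\to\cZ\to S$ be a family.
\begin{enumerate}
\item If the fibers over $s_1,\dots,s_j\in S$ are admissible, then the family has a cusp form $\sigma$ such that $(\cZ,\Gamma_\sigma)$ is a family of K-semistable log Fano pairs near each $s_i$.
\item Semistability, stability and admissibility are open conditions on $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(W,W^0)$ be a Hodge system of the family. By Lemma \ref{lem-hodge}, it restricts to a Hodge system of every fiber. For (1), take $m\gg0$ and let $\sigma$ be the product of sufficiently many general members of $W^{m-1}W^0$. Then apply Proposition \ref{prop-boundary} (3), Lemma \ref{lem-general} and (K3).

Each $\sigma_s$ is a cusp form, so (1) shows that admissibility is open. If $\cX_s$ is semistable or stable, take a product of general members of $W$ instead. Openness then follows from Proposition \ref{prop-boundary} (1), (K3) and \eqref{eq-beta}.
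\end{proof}

\subsection{Extension of families}
The next result is the reason for introducing cusp forms.

\begin{prop}\label{prop-ext}
Let $S$ be a smooth quasi-projective variety, $S_0\subset S$ a closed subset, and $S^\circ=S\setminus S_0$. Let $\cX^\circ\to\cZ^\circ\to S^\circ$ be a family with a cusp form $\sigma\neq0$, and let $A^\circ$ be a $\Q$-Cartier Weil divisor on $\cX^\circ$ that is ample over $\cZ^\circ$. Suppose that $(\cZ^\circ,\Gamma_\sigma)$ extends to a family $(\cZ,\Gamma)\to S$ of log Fano pairs. Assume that either
\begin{enumerate}[{\rm(a)}]
\item $S_0$ has codimension at least two, or
\item $(S,S_0)=(\mathbb A^1,0)$ and $\mu_{\cZ_0}(\sigma)=0$.
\end{enumerate}
Then, after a base change $t\mapsto t^e$ in case {\rm(b)}, there is a unique family $\cX\to\cZ\to S$ extending the given one such that the closure $A$ of $A^\circ$ is $\Q$-Cartier and ample over $\cZ$. It satisfies $\Gamma=\Gamma_\sigma$. If $\Gm$ acts on the data, the action extends to $\cX$.
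\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
In this step we construct $\cX$.

In case (b), choose $E_0$ attaining the minimum in \eqref{eq-mu} for $P=\cZ_0$. After the base change of degree $e(E_0/\cZ_0)$, Abhyankar's lemma lets us assume $e(E_0/\cZ_0)=1$.

Take a projective morphism $g\colon Y\to\cZ$ from a smooth variety which is a resolution of $\cX^\circ$ over $S^\circ$, and on which $E_0$ appears in case (b). Let $E$ be the sum of the prime divisors, other than $E_0$, that lie over $S_0$ or are exceptional over $\cX^\circ$. We may assume that $E$ is snc. Let $\Delta_Y$ be induced by $\Gamma$ and $\sigma$. By \eqref{eq-cbf}, its coefficients are less than $1$ and its coefficient along $E_0$ is zero. So $\Delta_Y$ is supported on $E$. For small $\epsilon>0$, we have
\[
K_Y+(1-\epsilon)E\sim_{\Q,\cZ}\Xi:=(1-\epsilon)E-\Delta_Y\ge0,\qquad\operatorname{Supp}\Xi=E.
\]
Moreover, $g_*\cO_Y(\lfloor m\Xi\rfloor)=\cO_\cZ$ for all $m\ge0$. Indeed, this can be checked in codimension one. It is clear on $\cZ^\circ$, and it holds at $\cZ_0$ in case (b) because $E_0\not\subset E$.

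Over $\cZ^\circ$, a small $\Q$-factorialization of $\cX^\circ$ is a good minimal model of the klt pair $(Y,(1-\epsilon)E)$. By \cite[Theorem 1.1]{HX}, this pair has a good minimal model $Y'$ over $\cZ$. The transform of $\Xi$ on $Y'$ is relatively semiample, and its multiples have no sections other than those from $\cO_\cZ$. So it is zero. Thus $Y\dashrightarrow Y'$ contracts exactly $E$. The variety $Y'$ is $\Q$-factorial and klt, and $K_{Y'}\sim_{\Q,\cZ}0$.

The transform of $A^\circ$ on $Y'$ is big over $\cZ$, so it has an ample model $f\colon\cX\to\cZ$ by \cite{BCHM}. This agrees with $\cX^\circ$ over $S^\circ$, and the subboundary induced on $\cX$ by $\Gamma$ and $\sigma$ is zero.
\end{step}

\begin{step}
We show that the fibers of $\cX\to S$ are klt.

For every snc divisor on $S$, adding its pullback to $(\cZ,\Gamma)$ gives an lc pair. By \eqref{eq-cbf}, the same holds for $\cX$. Hence $\cX\to S$ is flat and locally stable \cite[Corollary 4.55]{Ko}.

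Let $s\in S_0$, and let $C\subset S$ be a smooth locally closed curve with $C\cap S_0=\{s\}$. Then $\cX_C$ is normal, and $\sigma_C$ is a nonzero cusp form by Lemma \ref{lem-hodge}. The subboundary induced on $\cX_C$ by $\Gamma_C$ and $\sigma_C$ is zero. Take an lc place of $(\cX_C,\cX_s)$, for example a component of $\cX_s$. It lies over some divisor $P$ over $\cZ_C$, and \eqref{eq-cbf} gives
\[
0\ge a_{(\cZ_C,\Gamma_C+\cZ_s)}(P)+\mu_P(\sigma_C).
\]
Both terms are nonnegative, and $(\cZ_C,\Gamma_C+\cZ_s)$ is plt. Therefore $P=\cZ_s$ and $\mu_P(\sigma_C)=0$. In particular, $\cZ_s$ is not a cusp.

Over the local ring of $\cZ_C$ at $\cZ_s$, the variety $\cX_C$ is a locally stable model as in \S\ref{subsec-hodge}. So it has exactly one lc place there. Hence $(\cX_C,\cX_s)$ is plt and $\cX_s$ is klt. Since $f$ has connected fibers, $f_s$ is a contraction. Thus $\cX\to\cZ\to S$ is a family, and $\Gamma=\Gamma_\sigma$.
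\end{step}

\begin{step}
Any two extensions are isomorphic in codimension one. This is clear in case (a). In case (b), the central fiber is the unique divisor attaining the minimum in \eqref{eq-mu} for $\cZ_0$. Hence $\cX=\mathbf{Proj}_\cZ\bigoplus_mf_*\cO_\cX(mA)$ is unique. The same description shows that this algebra is preserved by a $\Gm$-action on the data.\qedhere
\end{step}
\end{proof}

\section{Construction of moduli}\label{sec-con}

Fix $r$ and $l$ as in Proposition \ref{prop-bdd}. As in \cite{HH}, brackets denote universal hulls in the sense of \cite[Chapter 9]{Ko}.

\begin{defn}\label{defn-stack}
For a scheme $S$ of finite type over $\C$, let $\sM^{\rm ss}(S)$ be the groupoid of pairs $(\pi\colon\cX\to S,\sA)$ such that
\begin{enumerate}[(i)]
\item $\pi$ is flat and projective, $\sA$ is a coherent sheaf flat over $S$, and every closed fiber is $(X,\cO_X(A))$ for some $(X,A)\in\mathfrak Z$,
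\item $\omega_{\cX/S}^{[r]}$ and $\sA^{[r]}$ exist as line bundles, and
\item $\pi_*\omega_{\cX/S}^{[-jr]}$ is locally free and commutes with base change for all $j\ge0$.
\end{enumerate}
We put $\cZ=\mathbf{Proj}_S\bigoplus_j\pi_*\omega_{\cX/S}^{[-jr]}$ and $\cL=\frac1r\cO_\cZ(1)$. Every object has the scalar automorphisms of $\sA$.
\end{defn}

Let $\cX\to\cZ\to S$ be a family over a smooth variety, with a $\Q$-Cartier Weil divisor $A$ such that the fibers belong to $\mathfrak Z$. Then $(\cX,\cO_\cX(A))$ is an object of $\sM^{\rm ss}(S)$. Indeed, $\cX$ is klt, so $\Q$-Cartier divisorial sheaves are Cohen--Macaulay \cite[Corollary 5.25]{KM}. They are therefore flat over $S$ with reflexive fibers. This gives (i), and with Proposition \ref{prop-bdd} it gives (ii). Condition (iii) follows from the invariance of anti-plurigenera \cite[Theorem 4.8]{HH}.

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
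\setcounter{step}{0}
\begin{step}
We show that $\sM^{\rm ss}$ is a finite disjoint union of stacks $[\mathsf H/G]$, with $\mathsf H$ of finite type and $G$ a product of two general linear groups.

Put $\mathscr H=\sA^{[r]}\otimes\omega^{[-lr]}_{\cX/S}$. By effective base point freeness and Kawamata--Viehweg vanishing, there is a fixed $m$ such that, on every fiber, $\mathscr H^m$ is very ample and $\sA\otimes\mathscr H^m$ is globally generated. We may also assume that their twists by nonnegative powers of $\mathscr H^m$ have no higher cohomology. The degrees are fixed, so only finitely many Hilbert polynomials occur. We fix them.

Frames of $\pi_*\mathscr H^m$ and $\pi_*(\sA\otimes\mathscr H^m)$ determine a point of a relative Quot scheme over a Hilbert scheme, together with an isomorphism $\mathscr H^m\cong\cO(1)$. The conditions on such data, other than semistability, are locally closed, as in \cite[Proposition 5.6]{HH}:
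\begin{itemize}
\item It is open that the fibers be normal and connected, that the sheaves be reflexive of rank one, and that the given sections be bases with no higher cohomology.
\item Condition (ii), and the existence of the isomorphism locally on the base, are locally closed by the theory of hulls \cite[Theorem 9.40 and Proposition 9.42]{Ko}.
\item It is then open that $X$ be klt and that $-rK_X$ be base point free. For the latter, use the constancy of $h^0(X,-rK_X)$ along curves on which $-K_X$ is relatively semiample; alternatively, impose (iii) for $j=1$ first.
\item Given these, (iii) defines a closed subscheme with the same support, and the numerical data are locally constant.
\end{itemize}
In the third item we take the second route: (iii) for $j=1$, with one of the finitely many possible ranks, is locally closed, and base point freeness is open on that locus. Finally, semistability is open by Proposition \ref{prop-open} applied to the normalization. This gives $\mathsf H$. The diagonal is affine because the isomorphism schemes of polarized schemes and of flat coherent sheaves are affine.

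By Proposition \ref{prop-open}, the stable locus $\sM^{\rm s}$ and the admissible locus $\sM^{\rm ad}$ are open.
\end{step}

\begin{step}
We show that $\sM^{\rm ad}$ has a separated good moduli space.

By \cite[Theorem A and Remark 5.5]{AHLH}, it suffices to extend every morphism $[(S_R\setminus0)/\Gm]\to\sM^{\rm ad}$ over $[S_R/\Gm]$. Write $R$ as the local ring of a smooth affine variety $B$ at a prime divisor. Spread $S_R$ out to a smooth variety $S$ over $B$, and let $S_0$ be the closure of $0$. It has codimension two. After shrinking $B$, we have an equivariant family over $S\setminus S_0$ with admissible fibers.

There are two invariant prime divisors of $S_R$ through $0$. By Proposition \ref{prop-open} (1), there is a cusp form $\sigma$ giving K-semistable pairs at a general point of each. It is $\Gm$-invariant by Lemma \ref{lem-hodge} (2). The K-semistable locus is thus open and invariant, so it contains $S_R\setminus0$.

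By (K4), after shrinking $B$, the pair with boundary $\Gamma_\sigma$ extends to an equivariant family of K-semistable log Fano pairs over $S$. Proposition \ref{prop-ext} (a) extends $\cX$ and $A$ equivariantly. The linearization of $\sA$ extends by reflexivity. Each $\sigma_s$ is a cusp form, so the new fibers are admissible.
\end{step}

\begin{step}
We show that the closed points of $\sM^{\rm ad}$ are the polystable objects.

Let $x=(X,A)$ be closed, and let $\sigma$ be a cusp form with $(Z,\Gamma_\sigma)$ K-semistable. Suppose $\beta_X(P)=0$. By \eqref{eq-beta}, we have $\beta_{\Gamma_\sigma}(P)=\mu_P(\sigma)=0$. By (K1), $P$ defines a test configuration $\cZ$ with K-semistable fibers, and $\mu_{\cZ_0}(\sigma)=0$ by \eqref{eq-bc}. Apply Proposition \ref{prop-ext} (b) to $(X,A)\times\Gm$. We get a morphism $[\mathbb A^1/\Gm]\to\sM^{\rm ad}$ sending $1$ to $x$. Since $x$ is closed, it factors through the classifying stack of the stabilizer of $x$. So it comes from a one-parameter subgroup $\rho$, and $\wt_\rho$ is a positive multiple of $\ord_P$. Thus $X$ is polystable.

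Conversely, let $x=(X,A)$ be polystable. It is admissible by Proposition \ref{prop-boundary} (2). By the Hilbert--Mumford criterion \cite{AHLH}, there is an equivariant family $\cX\to\cZ\to\mathbb A^1$ degenerating $x$ to a closed point. As in Step 2, choose an invariant cusp form $\sigma$ giving K-semistable pairs on all fibers. Put $v=\ord_{\cZ_0}|_{\C(Z)}$.

Suppose that $v$ is nontrivial. Then it is a multiple of some $\ord_P$ with $\beta_{\Gamma_{\sigma_1}}(P)=0$. Since $\sigma_0\ne0$, we have $\mu_{\cZ_0}(\sigma)=0$, so $\mu_P(\sigma_1)=0$ by \eqref{eq-bc}. Hence $\beta_X(P)=0$.

In all cases, after a base change, $v=\wt_\rho$ for a possibly trivial one-parameter subgroup $\rho$ of $\Aut(X)$. So $\cZ$ is the product configuration of $\rho$. The product configuration of $\rho$ on $X$ is another extension over $\cZ$. On it, the closure of $A\times\Gm$ is linearly equivalent to the pullback of $A$, since $\mathrm{Cl}(X\times\mathbb A^1)=\mathrm{Cl}(X)$. By the uniqueness in Proposition \ref{prop-ext}, the central fiber is isomorphic to $x$. Thus $x$ is closed.
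\end{step}

\begin{step}
Every point of $\sM^{\rm ad}$ specializes to a closed point, and $\sM^{\rm ad}$ is open and contains all polystable points. Hence $\sM=\sM^{\rm ad}$.

The open substack $\sM^{\rm s}$ consists of closed points. So it is the preimage of an open subspace $M^{\rm s}\subset M$, and its stabilizers are reductive. If $X$ is stable, the argument of Step 3 shows that every equivariant degeneration of $(X,A)$ in $\sM$ is trivial. In particular, every one-parameter subgroup of the stabilizer acts trivially on $X$. So the stabilizers are finite modulo scalars. By Luna's slice theorem, the rigidification is, \'etale locally over $M^{\rm s}$, a quotient of an affine scheme by a finite group. Hence it is a separated Deligne--Mumford stack.\qedhere
\end{step}
\end{proof}

The following example is modeled on the strictly semistable Weierstrass fibrations of Miranda \cite{Mi}.

\begin{ex}\label{ex}
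Let $R=\C[\varpi]_{(\varpi)}$. Over $\Spec R[s]\setminus0$, consider the rational Weierstrass surfaces
\[
y^2=x^3-3z^2x+z^3(2+\varpi+s^6z^3)
\]
over $\mathbb P^1_z$, with $A$ the zero section. This family is equivariant for the weights $(2,3,2,-1)$ on $(x,y,z,s)$. The discriminant is a constant multiple of $z^6(\varpi+s^6z^3)(4+\varpi+s^6z^3)$, and the singular fibers have types $I_1$, $I_0^*$ or $I_3^*$. So $u=1$ and the coefficients of $B_Z$ are at most $\frac12$. All these surfaces are therefore semistable.

Along $s=0$, the $j$-invariant of the fibers is $-6912/(\varpi(4+\varpi))$. If the family extended over $0$ in $\sM^{\rm ss}$, the fiber over the generic point of $\cZ_0$ would be a smooth curve of genus one. Then $j$ would be regular there, which is false. Thus $\sM^{\rm ss}$ is not $\Theta$-reductive, and it has no good moduli space by \cite[Theorem A]{AHLH}.
\end{ex}

\section{Quasi-projectivity}\label{sec-qp}

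\subsection{Descent of ampleness}
Let $\Omega$ be an algebraic closure of $\C(t)$, with an extension of the $t$-adic absolute value. The next lemma adapts the method of sections vanishing at the boundary, due to Bakker--Brunebarbe--Tsimerman \cite[\S5]{BBT}.

\begin{lem}\label{lem-descent}
Let $\nu\colon Y'\to Y$ be a finite surjection of separated algebraic spaces of finite type, and let $\Lambda$ be a line bundle on $Y$. Let $U\subset H^0(Y',\nu^*\Lambda)$ be a finite-dimensional base point free system that defines a quasi-finite morphism to a projective space. For $\gamma'\in Y'(\Omega)$, define a norm on the line $\Lambda_{\nu(\gamma')}$ by $\max_{s\in U}|s(\gamma')|=1$. Suppose that this norm depends only on $\nu(\gamma')$. Then $Y$ is a scheme and $\Lambda$ is ample.
\end{lem}

\begin{proof}
By Zariski's main theorem, $Y'$ is a schematically dense open subscheme of a scheme $\overline Y{}'$ finite over the projective space. The norms are those given by the ample line bundle $\cO(1)$ on $\overline Y{}'$. Let $\mathcal I$ be the ideal of the boundary $\overline Y{}'\setminus Y'$. Call $s\in H^0(Y,\Lambda^m)$, with $m>0$, \emph{small} if $|s(\gamma)|<1$ for every $\gamma\in Y(\Omega)$ that does not extend to the valuation ring. Since $\nu$ is finite, these are the $\gamma$ whose lifts specialize to the boundary.

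We first claim that if $s$ is small, then $\nu^*s^e\in H^0(\overline Y{}',\mathcal I(me))$ for $e\gg0$. Let $\widehat Y$ be the schematic closure of the graph of $\nu^*s$ in the projective completion of $\cO(m)$. Testing on curves, we see that its points over the boundary lie in the zero section. So $\widehat Y\to\overline Y{}'$ is finite, and locally $\nu^*s$ lies in the radical of $\mathcal I\cO_{\widehat Y}$. A power of $\mathcal I$ annihilates $\cO_{\widehat Y}/\cO_{\overline Y{}'}$, and the claim follows. In particular, the nonvanishing locus of $\nu^*s$ is affine. By Chevalley's theorem for algebraic spaces, so is the nonvanishing locus $Y_s$.

It is therefore enough to find, for each $y\in Y$, a small section with $s(y)\ne0$. The hypotheses pass to closed subspaces, so we argue by Noetherian induction. The case of a reduced point is trivial.

Suppose that $Y$ is not reduced. Take an ideal $\mathcal J\ne0$ with $\mathcal J^2=0$, and a small section $s$ on $V(\mathcal J)$ with $s(y)\ne0$. If $o\in H^1(\mathcal J\otimes\Lambda^m)$ is the obstruction to lifting $s$, then the obstruction for $s^e$ is $es^{e-1}o$. This vanishes for $e\gg0$, because the nonvanishing locus of $s$ is affine. Any lift is small.

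Suppose that $Y$ is reduced. Let $\widetilde Y$ be its normalization, $\mathfrak c$ the conductor, and $Y_1=V(\mathfrak c\,\mathfrak m_y)$. Take a small section $s_1$ on $Y_1$ with $s_1(y)\ne0$. Apply the claim to the schematic closure of $\nu^{-1}(Y_1)$, and use Serre vanishing. After replacing $s_1$ by a power, $\nu^*s_1$ extends to a section $s'\in H^0(\overline Y{}',\mathcal I(m))$.

Each component of $\widetilde Y$ has a finite normal Galois cover that maps to $Y'$ over $Y$. Averaging over the Galois groups gives an $\cO_Y$-linear map $\tau\colon\nu_*\cO_{Y'}\to\cO_{\widetilde Y}$ with $\tau(1)=1$. Put $s=\tau(s')$. If $\tilde s_1$ is a local lift of $s_1$ to $Y$, then $s'-\tilde s_1\in\mathfrak c\,\mathfrak m_y\cO_{Y'}$. Hence
\[
s-\tilde s_1\in\mathfrak c\,\mathfrak m_y\cO_{\widetilde Y}\subset\mathfrak m_y.
\]
So $s$ is a section on $Y$, and $s(y)\ne0$. Finally, $s(\gamma)$ is an average of values of $s'$ at lifts of $\gamma$. All these lifts define the same non-Archimedean norm. Thus $s$ is small.
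\end{proof}

\subsection{Families over curves}
The following is a form of the CM minimization principle (cf.~\cite{Hat24}). We give the proof, which uses the comparison of lattices from \cite{BX}, because we allow the boundary to contain the special fiber.

\begin{lem}\label{lem-min}
Let $(C,0)$ be a germ of a smooth curve, and let $\cZ\to C$ be flat and projective with normal connected fibers of dimension $n$. Let $\Gamma\ge0$ be such that $\cL=-(K_{\cZ/C}+\Gamma)$ is relatively ample. Let $(\cZ',\Gamma')\to C$ be a family of K-semistable log Fano pairs that agrees with $(\cZ,\Gamma)$ over $C\setminus0$, and put $\cL'=-(K_{\cZ'/C}+\Gamma')$. Then
\[
-\langle\cL^{n+1}\rangle=-\langle\cL'^{\,n+1}\rangle+c\,[0]\qquad\text{with }c\ge0.
\]
\end{lem}

\begin{proof}
Let $t$ be a uniformizer and $m$ sufficiently divisible. Choose a basis $s_1,\dots,s_{N_m}$ of $H^0(\cZ',m\cL')$ such that the $t^{b_i}s_i$ form a basis of $H^0(\cZ,m\cL)$. Let $D_i'$ be the divisor of $s_i$ on $\cZ'$, and put $D'=\frac1{mN_m}\sum D'_i$. Then $D'|_{\cZ'_0}$ is a basis type divisor. By \cite{BJ} and inversion of adjunction, $(\cZ',\Gamma'+\cZ_0'+\delta_mD')$ is lc for some numbers $\delta_m\to1$. So $\ord_{\cZ_0}D'\le a/\delta_m$, where $a=a_{(\cZ',\Gamma'+\cZ'_0)}(\cZ_0)$.

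Adding $\frac1m$ times the divisor of $t^{b_i}s_i$ to $(\cZ,\Gamma+\cZ_0)$ and to $(\cZ',\Gamma'+\cZ'_0)$ gives crepant subpairs. The log discrepancy of $\cZ_0$ for the first one is nonpositive. Hence $ma\le b_i+\ord_{\cZ_0}D'_i$. Averaging over $i$, we get
\[
\frac1{mN_m}\sum_ib_i\ge a\,(1-\delta_m^{-1}).
\]
By the Knudsen--Mumford expansion \cite{KnM}, the left side tends to a positive multiple of $c$.
\end{proof}

\begin{lem}\label{lem-fill}
Let $(C,0)$ be a pointed smooth curve. Let $\cX\to\cZ\to C\setminus0$ be a family with semistable fibers that has a Hodge system of weight $k$. After a finite base change, $(\cZ,\cL)$ has an extension $(\overline\cZ,\overline\cL)$ over $0$ with the following property.

For every Hodge system $W$ of weight $k$, every $N\ge\dim W+2$ and general $\bw\in W^N$, the $w_i$ are regular sections of $-k(K_{\overline\cZ/C}+\overline\cL)$, and the pair $(\overline\cZ,\Gamma_\bw)$ they define is a family of K-semistable log Fano pairs near $0$.
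\end{lem}

\begin{proof}
Fix $W$ and $N$. Choose a countable algebraically closed field $k_0$ over which all the data are defined. Take a general $\bw\in W^N$ whose coordinates are algebraically independent over $k_0$. The general fiber of $(\cZ,\Gamma_\bw)$ is K-semistable.

By a \emph{filling} we mean an extension of $(\cZ,\Gamma_\bw)$, after a finite base change, to a family of K-semistable log Fano pairs over a point above $0$. Its special fiber gives a valuation $v$, which we normalize to have value $1$ on a uniformizer of $C$. Put
\[
p=\bigl(v(w_i/w_1)\bigr)_i\in\Q^N/\Q(1,\dots,1).
\]
Let $\Pi$ be the set of these vectors. It is nonempty by (K5). It is $\mathfrak S_N$-invariant, since each permutation of the $w_i$ is induced by an automorphism of $\C$ over $k_0$.

We claim that $\Pi$ is convex over $\Q$. Put two fillings over a common DVR $R$. By (K4), they define a family over $\Spec R[x,y]/(xy-\varpi)$. Its boundary does not contain the fiber over $0$. So at the generic point of this fiber, $w_i/w_1$ is a unit times $x^{b_i}y^{c_i}$. Here $(b_i)$ and $(c_i)$ are the orders along the two special fibers. For positive integers $\alpha$ and $\alpha'$, pull back by $x=\tau^\alpha$ and $y=\tau^{\alpha'}$, where $\tau^{\alpha+\alpha'}=\varpi$. We obtain a filling whose vector is the convex combination of the two given ones with weights proportional to $\alpha$ and $\alpha'$. This proves the claim.

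Averaging over $\mathfrak S_N$ gives $0\in\Pi$. Let $\overline\cZ$ be a corresponding filling. Define $\overline\cL$ by requiring that $w_1$ have order zero along $\overline\cZ_0$. Then every $w_i$ has order zero, so the boundary of the filling is $\Gamma_\bw$. Thus $W$ consists of regular sections, and $W|_{\overline\cZ_0}$ is semistable.

Let $W'$ be any Hodge system of weight $k$. On a complete model, $W$ and $W'$ are base point free systems of the same line bundle. Hence every $w'\in W'$ satisfies an equation
\[
w'^{\,j}+g_1w'^{\,j-1}+\dots+g_j=0,\qquad g_i\in\operatorname{Sym}^iW,
\]
and the same holds with $W$ and $W'$ exchanged. So $W'$ also consists of regular sections. Restricting these equations to $\overline\cZ_0$, we see that $W'|_{\overline\cZ_0}$ is nonzero and has the same function $\beta$ as $W|_{\overline\cZ_0}$. We conclude by Lemma \ref{lem-general} and (K3).
\end{proof}

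\subsection{Ampleness of the CM line bundle}

\begin{proof}[Proof of Theorem \ref{main} (3)]
\setcounter{step}{0}
\begin{step}
We descend $\lambda$ and construct a linear system.

The stabilizer of a closed point of $\sM$ is reductive. By Lemma \ref{lem-hodge} (2), each of its one-parameter subgroups preserves a K-semistable boundary $\Gamma_\sigma$, together with the identification of $-(K_Z+\Gamma_\sigma)$ with $L$. Its weight on $\lambda$ is a multiple of the Futaki invariant, so it is zero. The component groups of the stabilizers have bounded order. By \cite[Theorem 10.3]{Al}, $m\lambda$ descends to a line bundle $\Lambda$ on $M$ for sufficiently divisible $m$.

We may assume $\sM=[\mathsf H/G]$ with $G$ connected. Let $T$ be the normalization of $\mathsf H_{\rm red}$. Then $[T/G]$ has a good moduli space $M'$, and $\nu\colon M'\to M$ is finite and surjective \cite{Al}. Choose Hodge systems of a common weight $k$ on the components of $T$. We denote each of them by $W$, and fix $N\ge(\dim W)^2+2$.

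Consider the K-moduli space of log Fano pairs of dimension $n$ and volume $u$ whose boundary has denominator $kN$. By (K5), we may assume that sections $\theta_0,\dots,\theta_p$ of $m$ times the CM line bundle embed it in a projective space. The pairs $(\cZ_t,\Gamma_{\bw,t})$ are K-semistable on an open subset of $T\times W^N$, which meets each $\{t\}\times W^N$ by Proposition \ref{prop-boundary}. On this open set, the form $w_1\cdots w_N$ identifies their CM line bundle with $\lambda$. So we get sections $\theta_j(\bw)$ of $m\lambda$ without common zeros.

By (K5) and Lemma \ref{lem-min}, the $\theta_j(\bw)$ have no pole on any curve meeting this open set. Since $T\times W^N$ is normal, they are regular on it. They are thus polynomials in $\bw$, and their values span a finite-dimensional base point free space of sections on each component of $T$. Let $U\subset H^0(T,m\lambda)$ be the direct sum of these spaces. It is already spanned by the values at general $\bw$.

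We will also use the following homogeneity. Multiplication by a unit $c$ of the base acts on the $(n+1)$-fold Deligne pairing of an ample line bundle by a nonzero power of $c$. Hence there is $e\ne0$ such that
\begin{equation}\label{eq-hom}
\theta_j(cw_1,w_2,\dots,w_N)=c^e\,\theta_j(\bw).
\end{equation}
\end{step}

\begin{step}
We show that $U$ descends to $M'$ and satisfies the norm condition of Lemma \ref{lem-descent}.

Suppose that two morphisms from a punctured curve $C\setminus0$ to $T$ induce isomorphic objects of $\sM$. By Lemma \ref{lem-hodge}, they give two Hodge systems of weight $k$ for one family. Take $(\overline\cZ,\overline\cL)$ as in Lemma \ref{lem-fill}. For either system and general $\bw$, the $\theta_j(\bw)$ are regular sections of $-m\langle\overline\cL{}^{n+1}\rangle$ at $0$, and they do not all vanish there. So the two pullbacks of $U$ generate the same extension of $m\lambda$ over $0$.

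Apply this to the morphisms $c\mapsto t$ and $c\mapsto g(c)t$, where $t\in T$ and $g\colon C\to G$ is a curve. For $s\in U$, the function $c\mapsto(g(c)^*s)(t)$ has no pole on the completion of $C$, so it is constant. Since $G$ is connected, $s$ is invariant. Thus $U\subset H^0(M',\nu^*\Lambda)$.

Now take two points of $M'(\Omega)$ with the same image in $M$. Lift them to closed points of $[T/G]_\Omega$. Their images in $\sM_\Omega$ are closed and lie over the same point of $M$, so they are isomorphic. These lifts and this isomorphism are defined over the function field of a curve. By the first part of this step, the two norms agree.
\end{step}

\begin{step}
We show that the morphism defined by $U$ is quasi-finite on $M'$.

Suppose not. Since the union of the closed orbits is constructible, there is a smooth affine curve $C\to T$ with polystable fibers, nonconstant in $M$, such that $\dim U|_C=1$. We freely shrink $C$ and replace it by finite covers. We now write $\cX\to\cZ\to C$ for the induced family and $W$ for its Hodge system.

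Take $\bw\in W^N$ general. The $w_i$ span $W$ and lie on no quadric. By Proposition \ref{prop-boundary} (1) and (K3), the general fiber of $(\cZ,\Gamma_\bw)$ is K-polystable. The ratios of the $\theta_j(\bw)$ are constant, so these fibers are isomorphic to each other. We may thus assume
\[
(\cZ,\Gamma_\bw)=(Z,\Gamma)\times C.
\]
Each $\Gamma_{w_i}$ is then a product as well. So $w_i/w_1$ is a pure tensor in $\C(Z)\otimes_\C\C(C)$. Pure tensors are cut out by quadrics, so $w/w_1$ is a pure tensor for every $w\in W$. A linear space of pure tensors that contains $1\otimes1$ lies in $\C(Z)$ or in $\C(C)$. In the second case, \eqref{eq-hom} and $\dim U|_C=1$ show that each $w/w_1$ is constant. In both cases, $w/w_1\in\C(Z)$ for all $w\in W$.

Let $\overline C$ be the smooth completion of $C$, and let $c\in\overline C$. Then $\mu_{Z\times c}(w)$ is independent of $w\in W\setminus0$. It is therefore zero, because $W$ is a Hodge system. Choose an effective $D\sim_\Q-(K_Z+\Gamma)$ with $(Z,\Gamma+D)$ klt. Let $Y\to Z\times\overline C$ be a normal projective compactification of $\cX$. Let $\Delta_Y$ be induced by $(\Gamma+D)\times\overline C$ and $w_1\cdots w_N$.

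Over $C$, the divisor $\Delta_Y$ is the pullback of $D$, and $(Y,\Delta_Y)$ is klt there. The divisor $K_Y+\Delta_Y$ is $\Q$-linearly equivalent to the pullback of $K_{\overline C}$. By \eqref{eq-cbf}, every fiber of $Y\to\overline C$ has log canonical threshold exactly $1$. So the discriminant and the moduli part of $(Y,\Delta_Y)\to\overline C$ both vanish. By Theorem \ref{thm-cy} (2), we may assume $\cX=X\times C$, where $X$ carries a klt Calabi--Yau boundary $\Delta$.

The ample line bundles $r(A_c-lK_X)$ lie in one coset of $\mathrm{Pic}^0(X)$. By Theorem \ref{thm-cy} (4), $\Aut^0(X,\Delta)$ is an abelian variety of the same dimension as this coset. Its stabilizers on the coset are affine, hence finite, so it acts transitively. Thus the pairs $(X,rA_c)$ are all isomorphic. The $r$-torsion of $\mathrm{Cl}(X)$ is finite. So the $(X,A_c)$ fall into finitely many isomorphism classes, and $C\to M$ is constant. This is a contradiction.
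\end{step}

By Lemma \ref{lem-descent}, $M$ is a scheme and $\Lambda$ is ample. As $M$ is of finite type, it is quasi-projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (4)]
Put $H_\epsilon=\epsilon A-K_{\cX/S}$, where $A$ stands for $\frac1r\sA^{[r]}$. We use the CM line bundle in its Deligne pairing form
\[
\lambda_\epsilon=\langle K_{\cX/S},H_\epsilon^d\rangle-\frac{d\,(K_X\cdot H_\epsilon^{d-1})}{(d+1)(H_\epsilon^d)}\,\langle H_\epsilon^{d+1}\rangle,
\]
where the intersection numbers are taken on a fiber. Scalars act trivially on it, so it descends to $M^{\rm s}$. Ampleness is insensitive to nilpotents, so we may work over a reduced base. Put $\xi_j=\langle(-K_{\cX/S})^j,A^{d+1-j}\rangle$, and let $v$ be the volume of $A$ on a general fiber of $f$. We claim that
\begin{equation}\label{eq-xi}
\xi_j=0\quad(j>n+1),\qquad\xi_{n+1}=-v\lambda.
\end{equation}

Let $a$ and $b$ be large multiples of $r$. The sheaf $f_*\cO(bA)$ is flat over $S$ and commutes with base change. Its generic rank on each $\cZ_s$ is $\rho(b)=vb^{d-n}/(d-n)!+\cdots$. By \cite[Theorem 4]{KnM} applied on $\cZ$, the determinant of cohomology of $bA-aK_{\cX/S}$ is a polynomial in $a$ of degree at most $n+1$. Its leading coefficient is canonically determined by the Chow divisor of $f_*\cO(bA)$. This divisor is $\rho(b)$ times the Chow divisor of $\cO_\cZ$, since the equality holds on fibers and $S$ is reduced. So the leading coefficient is $\rho(b)\langle\cL^{n+1}\rangle/(n+1)!$. On the other hand, the same determinant is a polynomial in $(a,b)$ with top degree part $\langle(bA-aK_{\cX/S})^{d+1}\rangle/(d+1)!$. Comparing coefficients gives \eqref{eq-xi}.

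As $\epsilon\to0$, the ratio $-(K_X\cdot H_\epsilon^{d-1})/(H_\epsilon^d)$ tends to $n/d$. Hence, coefficientwise in $\xi_0,\dots,\xi_{n+1}$,
\[
\epsilon^{n-d}\lambda_\epsilon\longrightarrow\binom dn\Bigl(-1+\frac n{n+1}\Bigr)\xi_{n+1}=\frac v{n+1}\binom dn\lambda.
\]
The combinations of the $\xi_j$ on which scalars act trivially form a finite-dimensional space of $\Q$-line bundles on $M^{\rm s}_{\rm red}$. Ampleness is an open condition in such a space. So the assertion follows from (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The reduced structures of the stacks in \cite{HH} do not depend on $r$ \cite[Remark 5.7]{HH}. Being a scheme and ampleness are both insensitive to nilpotents. So we may assume that $r$ is sufficiently divisible.

For negative Kodaira dimension, the stack in \cite[Theorem 1.4]{HH} is a finite disjoint union, indexed by $h$, of open substacks of the rigidified stacks $\sM^{\rm s}$ with $n=1$. These are the loci where $\sA$ is invertible and ample. The stack in \cite[Theorem 1.3]{HH} is an open and closed substack of one of them, by the proof of that theorem. Thus the corollary follows from Theorem \ref{main}.
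\end{proof}

\begin{thebibliography}{ABHLX}
\bibitem[AH]{AH} H.~Abban and M.~Hattori, \emph{K-moduli for linear systems on Fano varieties}, arXiv:2612.22329.
\bibitem[Al]{Al} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[ABHLX]{ABHLX} J.~Alper, H.~Blum, D.~Halpern-Leistner and C.~Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).
\bibitem[AHLH]{AHLH} J.~Alper, D.~Halpern-Leistner and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[Am]{Am} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem[BBT]{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).
\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.
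\bibitem[Bi19]{Bi19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem[Bi21]{Bi21} C.~Birkar, \emph{Boundedness and volume of generalised pairs}, arXiv:2103.14935.
\bibitem[Bi22]{Bi22} C.~Birkar, \emph{Moduli of algebraic varieties}, arXiv:2211.11237.
\bibitem[Bi23]{Bi23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BJ]{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem[BLX]{BLX} H.~Blum, Y.~Liu and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).
\bibitem[BX]{BX} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).
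\bibitem[HX]{HX} C.~D.~Hacon and C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
\bibitem[HH]{HH} K.~Hashizume and M.~Hattori, \emph{On boundedness and moduli spaces of K-stable Calabi--Yau fibrations over curves}, arXiv:2305.01244.
\bibitem[HH2]{HH2} K.~Hashizume and M.~Hattori, \emph{K-moduli of quasimaps and on quasi-projectivity of moduli of K-stable Calabi--Yau fibrations over curves}, arXiv:2504.21519.
\bibitem[Ha22]{Hat} M.~Hattori, \emph{On K-stability of Calabi--Yau fibrations}, arXiv:2203.11460.
\bibitem[Ha24]{Hat24} M.~Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, Int. Math. Res. Not. (2024).
\bibitem[Ha26]{Hat26} M.~Hattori, \emph{On positivity of CM line bundles on the moduli space of klt good minimal models with $\kappa=1$}, arXiv:2601.18208.
\bibitem[Ji23]{Ji} X.~Jiang, \emph{Boundedness of klt good minimal models}, arXiv:2312.03313.
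\bibitem[Ji26]{Ji26} X.~Jiang, \emph{Quasi-projective moduli for polarized klt good minimal models}, arXiv:2605.09898.
\bibitem[KnM]{KnM} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).
\bibitem[Ko93]{Ko93} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).
\bibitem[Ko11]{Ko11} J.~Koll\'ar, \emph{Two examples of surfaces with normal crossing singularities}, Sci. China Math. 54 (2011).
\bibitem[Ko23]{Ko} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KX]{KX} J.~Koll\'ar and C.~Xu, \emph{Moduli of polarized Calabi--Yau pairs}, Acta Math. Sin. (Engl. Ser.) 36 (2020).
\bibitem[LL]{LL} C.~Li and Y.~Liu, \emph{K\"ahler--Einstein metrics and volume minimization}, Adv. Math. 341 (2019).
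\bibitem[LWX]{LWX} C.~Li, X.~Wang and C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).
\bibitem[LXZ]{LXZ} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
\bibitem[Mi]{Mi} R.~Miranda, \emph{The moduli of Weierstrass fibrations over $\mathbb P^1$}, Math. Ann. 255 (1981).
\bibitem[Xu]{Xu} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.
\bibitem[XuJ]{XuJ} J.~Xu, \emph{Homogeneous fibrations on log Calabi--Yau varieties}, Manuscripta Math. 162 (2020).
\bibitem[XZ20]{XZ} C.~Xu and Z.~Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).
\bibitem[XZ21]{XZ2} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
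\bibitem[Zh]{Zh} Z.~Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, Invent. Math. 226 (2021).
\end{thebibliography}

\end{document}
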